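\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ex}[prop]{Example}
\newtheorem{defi}[prop]{Definition}

\begin{document}

\title[K\"ahler-Ricci solitons on toric log Fano fibrations]{K\"ahler-Ricci solitons on toric log Fano fibrations and their curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the K\"ahler-Ricci soliton on any toric log Fano fibration is uniformly equivalent to the Guillemin metric, and that its curvature is bounded exactly when the moment polyhedron is simple. The same estimates show that all finite time singularities of the toric K\"ahler-Ricci flow are of Type I.
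\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

A shrinking K\"ahler-Ricci soliton is a K\"ahler metric $g$ with a function $f$ such that $\Ric+\nabla^2f=\frac12g$. These metrics model the finite time singularities of the K\"ahler-Ricci flow, and the spaces that carry them may be noncompact or singular. In the toric case each such space is described by a polyhedron.

Let $\nu_1,\dots,\nu_d$ be vectors spanning $\RR^n$, and put
$$l_i(y):=1+\la\nu_i,y\ra,\qquad P:=\{y\in\RR^n\mid l_i(y)>0,\ i=1,\dots,d\}.$$
We assume that no inequality is redundant. The polyhedron $P$ may be unbounded. It is called \emph{simple} if, at each point of $\bar P$, the normals $\nu_i$ of the facets through that point are linearly independent.

\begin{defi}
A soliton potential on $P$ is a smooth function $u$ with $D^2u>0$ and $Du(P)=\RR^n$ such that, for some $b\in\RR^n$,
\begin{equation}\label{eqn:soliton}
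\log\det D^2u=\la y,Du\ra-u-\la b,y\ra .
\end{equation}
\end{defi}

Let $T:=\RR^n/2\pi\ZZ^n$ and $(u^{jk}):=(D^2u)^{-1}$. A soliton potential defines a shrinking K\"ahler-Ricci soliton on $P\times T\cong(\CC^*)^n$ by
\begin{equation}\label{eqn:metric}
g=u_{jk}\,dy_jdy_k+4u^{jk}\,d\theta_jd\theta_k,\qquad f=\la b,y\ra .
\end{equation}
The same formula for $g$, applied to $u^0:=\sum_il_i\log l_i$, gives the Guillemin metric.

We call $P$ \emph{rational} if $\beta_i\nu_i$ is a primitive vector of $\ZZ^n$ for some numbers $\beta_i>0$. Its normal fan then defines a toric variety $X$ with invariant divisors $E_i$. The pair $(X,\sum(1-\beta_i)E_i)$ is a toric log Fano fibration over an affine toric variety, which is a point when $P$ is bounded. If $P$ is simple and all $\nu_i$ lie in $\ZZ^n$, the pair is an orbifold. Toric Fano orbifolds correspond to bounded simple $P$ with all $\beta_i=1$.

The size of the curvature will be governed by the following function.

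\begin{defi}
For $y\in\bar P$, let
$$\sigma(y):=\min\Big\{\max_{i\in I}l_i(y)\ \Big|\ (\nu_i)_{i\in I}\text{ is linearly dependent}\Big\}.$$
If $d=n$, we put $\sigma:=\infty$.
\end{defi}

Our main theorem holds for every $P$, whether or not it is bounded, simple or rational.

\begin{theo}\label{thm:main}
\begin{enumerate}
\item There is a soliton potential $u$ on $P$, unique up to adding a linear function. For all $y\in P$ and $\xi\in\RR^n$,
\begin{equation}\label{eqn:main}
\max_i\frac{|\la\nu_i,\xi\ra|}{\sqrt{l_i}}\ \le\ \sqrt{D^2u(\xi,\xi)}\ \le\ e^{1/10}\sum_i\frac{|\la\nu_i,\xi\ra|}{\sqrt{l_i}} .
\end{equation}
In particular $d^{-1}D^2u^0\le D^2u\le e^{1/5}d\,D^2u^0$. The metric $g$ is Einstein if and only if $P$ is bounded with barycenter $0$.
\item If $d=n$, then $g$ is flat. Otherwise there is $C=C(P)$ such that, for all $y\in P$,
\begin{equation}\label{eqn:curv}
|\Rm|(y)\le\frac{C}{\sigma(y)},\qquad
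\sup_{y'\in P,\ |y'-y|\le C\sigma(y)}|\Rm|(y')\ge\frac{1}{C\sigma(y)} .
\end{equation}
The curvature of $g$ is bounded if and only if $P$ is simple.
\item If $P$ is rational, the metric completion of $(P\times T,g)$ is homeomorphic to $X$. In the orbifold case, $g$ extends to a complete orbifold K\"ahler-Ricci soliton on $X$ with bounded curvature. If $X$ is smooth and all $\beta_i=1$, then $|\Rm|\le C(n)$.
\end{enumerate}
\end{theo}

\begin{rem}
The flat soliton on $\CC^n$ shows that the lower bound in \eqref{eqn:main} is sharp, and that $e^{1/10}<1.11$ cannot be replaced by a number less than $1$. We have not been able to decide whether it can be replaced by $1$.
\end{rem}

The proof also applies to flows that are not self-similar.

\begin{theo}\label{thm:flow}
Let $g(t)$, $0\le t<t_*<\infty$, be a $T$-invariant K\"ahler-Ricci flow on a compact toric manifold or orbifold of any dimension. Then $|\Rm|\le C/(t_*-t)$ for some constant $C$.
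\end{theo}

Existence of solitons is due to Wang and Zhu \cite{WZ} on toric Fano manifolds and to Shi and Zhu \cite{SZ} on toric Fano orbifolds; see also Donaldson \cite{Do2} and Legendre \cite{Le}. Berman and Berndtsson \cite{BB} found singular solitons on all compact toric log Fano varieties. For arbitrary $P$, a weak solution and its uniqueness follow from Cordero-Erausquin and Klartag \cite{CK}. Recently Collins, Huang, Tong and Xu \cite{CHTX} treated unbounded simple rational $P$. They proved local boundary regularity, completeness and a volume growth estimate. F.~Wang and Zhu \cite{WZ2} obtained an overlapping existence result. By uniqueness, the metrics of \cite{CHTX} are the ones studied here; see also Cifarelli \cite{Ci}.

Thus the new content of Theorem \ref{thm:main} is the global estimate \eqref{eqn:main}, which holds at infinity and at non-orbifold singularities, together with the curvature estimates. For smooth shrinking K\"ahler-Ricci solitons, Li and Zhang \cite{LZ} bounded the scalar curvature in all dimensions, and the full curvature is treated in complex dimension three in \cite{LOQW}. To our knowledge a bound on the full curvature was not known for toric solitons in higher dimensions.

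For the flow, the Type I bound was known for surfaces \cite{CHM,CCHZ,XZ}, under symmetry assumptions such as those of \cite{FT}, and for the scalar curvature \cite{JS}. It fails on some non-toric Fano manifolds \cite{LTZ}.

The lower bound in \eqref{eqn:main} comes from a maximum principle related to Klartag's Hessian bound \cite{Kl} and to the completeness estimate of \cite{CHTX}. For the upper bound we write $Du$ as a combination of Green potentials, one for each divisor $E_i$. We then prove a gradient estimate of Cheng-Yau type \cite{CY} for each potential, with an absolute constant. The approximation of $P$ by bounded polytopes follows \cite{CHTX,WZ2}.

Section \ref{section:metrics} contains the basic formulas and two differential inequalities. Section \ref{section:equation} derives the a priori estimates on compact orbifolds, and section \ref{section:existence} passes to a general polyhedron. In section \ref{section:curvature} we estimate the curvature, finish the proofs of both theorems, and discuss two examples.

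\section{K\"ahler metrics on a toric orbifold}\label{section:metrics}

In this section $X$ is a compact toric orbifold whose facet normals $\nu_i$ are lattice vectors, not necessarily primitive. Let $g(t)$ be a $T$-invariant K\"ahler solution of $\partial_tg=-2\Ric$ on $X$. We recall the standard description of such metrics from \cite{Gu,Ab}.

On the open orbit, with coordinates $\exp(x_j/2+\sqrt{-1}\theta_j)$, we have $g=\phi_{jk}(dx_jdx_k+4d\theta_jd\theta_k)$. The convex function $\phi(x,t)$ can be chosen so that $\partial_t\phi=\log\det D^2\phi$. Let $y=D\phi$ be the moment map and $U(y,t)$ the Legendre transform of $\phi$. Then $x=DU$, the metric has the form \eqref{eqn:metric}, and
\begin{equation}\label{eqn:flow}
\partial_tU=\log\det D^2U\quad\text{on }P_t=\{l_i>0,\ i=1,\dots,d\},
\end{equation}
where now $l_i=\lambda_i-t+\la\nu_i,y\ra$ for some constants $\lambda_i$. We have $E_i=\{l_i=0\}$. The field $\nabla l_i$ is real holomorphic, and $J\nabla l_i$ is a Killing field tangent to the $T$-orbits.

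Suppose that $\nu_1,\dots,\nu_n$ are independent, and use them as a basis for $x$ and $\theta$. Then
\begin{equation}\label{eqn:chart}
z_i=\exp\big((x_i-\gamma_i)/2+\sqrt{-1}\theta_i\big),\qquad i=1,\dots,n,
\end{equation}
with arbitrary constants $\gamma_i$, are uniformizing coordinates on the set where $l_j>0$ for all $j>n$. The functions $x_i-\log l_i$ are smooth there. Consequently $x-\sum_i\nu_i\log l_i$ is smooth on all of $X$.

Let $\Box:=\partial_t-\Delta$, with the time derivative taken at a fixed point of $X$. On invariant functions $\Delta=\phi^{jk}\partial_{x_j}\partial_{x_k}$. Hence $\Box x=0$, $\Box y=0$ and $\Box l_i=-1$. We also have
\begin{equation}\label{eqn:dual}
|\nabla\la\xi,x\ra|^2=D^2U(\xi,\xi),\qquad g(\nabla l_i,\nabla\la\xi,x\ra)=\la\nu_i,\xi\ra .
\end{equation}
Define $\rho_i:=|\nabla l_i|^2/l_i$. Then
\begin{equation}\label{eqn:logl}
\Box\log l_i=\frac{\rho_i-1}{l_i}.
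\end{equation}
The left side extends smoothly across $E_i$, because $x_i-\log l_i$ does. So $\rho_i$ is smooth on $X$ and $\rho_i=1+O(l_i)$.

For the rest of this section we fix $i$ and omit it. We use the Bochner formula $\Box|\nabla h|^2=-2|\nabla^2h|^2$, valid whenever $\Box h$ is constant.

\begin{lem}\label{lem:rho}
Where $l>0$ and $\rho>0$, we have $\Box\log|\nabla l|^2\le0$ and $\Box\log\rho\le(1-\rho)/l$.
\end{lem}

\begin{proof}
Put $\Theta=|\nabla l|^2$. Since $\nabla^2l$ is $J$-invariant, evaluating it on $\nabla l$ and $J\nabla l$ gives $|\nabla^2l|^2\ge|\nabla\Theta|^2/(2\Theta)$. Therefore
$$\Box\log\Theta=-2|\nabla^2l|^2/\Theta+|\nabla\Theta|^2/\Theta^2\le0.$$
The second inequality follows from \eqref{eqn:logl}.
\end{proof}

The next lemma is the key computation. Set
$$\psi(\rho):=\frac{\rho^5-1}{5}\quad(0\le\rho\le1),\qquad\psi(\rho):=\log\rho\quad(\rho\ge1).$$
Note that $\psi\ge-\frac15$ and $\psi(\rho)\ge\log\rho$.

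\begin{lem}\label{lem:key}
Let $G$ be a $T$-invariant solution of $\Box G=0$ near a point where $l>0$ and $\nabla G\ne0$. Put
$$\Phi:=\log(l|\nabla G|^2)+\psi(\rho),\qquad\tilde\Phi:=\log(l|\nabla G|^2)+\log\rho .$$
\begin{enumerate}
\item If $\rho<1$ and $\nabla\Phi=0$ at the point, then $\Box\Phi<0$ there.
\item If $\rho>0$ and $\nabla\tilde\Phi=0$ at the point, then $\Box\tilde\Phi\le0$ there.
\end{enumerate}
\end{lem}

\begin{proof}
Write $Q=|\nabla G|^2$, $\Theta=|\nabla l|^2$ and $V=\nabla G/|\nabla G|$. Then $\nabla^2G(V,\cdot)=\frac12\sqrt Q\,d\log Q$ and
$$\Box\log Q=-2|\nabla^2G|^2/Q+|\nabla\log Q|^2 .$$
If $\rho=0$ at the point, then $\nabla l=0$, $\nabla\psi(\rho)=0$ and $\Box\psi(\rho)=0$ there. So $\nabla\Phi=0$ gives $\nabla Q=0$, and $\Box\Phi\le\Box\log l=-1/l<0$.

Assume now $\rho>0$. Let $K=J\nabla l$ and $W=K/|K|$. As $G$ is invariant, $W\perp V$. As $K$ is Killing, $\nabla_KK=-\frac12\nabla\Theta$. Hence
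$$\nabla^2G(W,W)=\tfrac12\sqrt Q\;V(\log\Theta).$$
In an orthonormal frame beginning with $V,W$ we see that
$$|\nabla^2G|^2\ge2|\nabla^2G(V,\cdot)|^2-\nabla^2G(V,V)^2+\nabla^2G(W,W)^2 .$$
It follows that
\begin{equation}\label{eqn:logQ}
\Box\log Q\le\tfrac12\big(V(\log Q)^2-V(\log\Theta)^2\big).
\end{equation}
Since $\tilde\Phi=\log Q+\log\Theta$, this inequality and Lemma \ref{lem:rho} prove (2).

For (1), put $p=\rho^5$, $\mu=V(\log l)$ and $\eta=V(\log\rho)$. Then $\mu^2\le\rho/l$ and $V(\log\Theta)=\mu+\eta$. The condition $\nabla\Phi=0$ gives $V(\log Q)=-(\mu+p\eta)$. By Lemma \ref{lem:rho},
$$\Box\psi(\rho)=p\,\Box\log\rho-5p|\nabla\log\rho|^2\le p(1-\rho)/l-5p\eta^2 .$$
Add this to \eqref{eqn:logl} and \eqref{eqn:logQ}. With $\kappa:=\frac12(1-p^2)+5p$, we obtain
\begin{align*}
-\Box\Phi&\ge\kappa\eta^2+(1-p)\mu\eta+\frac{(1-p)(1-\rho)}{l}\\
&\ge\frac{(1-p)(1-\rho)}{l}\Big(1-\frac{\rho+\rho^2+\dots+\rho^5}{4\kappa}\Big).
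\end{align*}
Young's inequality gives $\rho^j\le1-\frac j5+\frac j5p$. So $\rho+\dots+\rho^5\le2+3p$, while $4\kappa\ge2+18p$. Thus $\Box\Phi<0$.
\end{proof}

\section{K\"ahler-Ricci soliton equation on compact toric orbifolds}\label{section:equation}

Let $u$ be a soliton potential on $P$. It generates the solution
\begin{equation}\label{eqn:selfsimilar}
U(y,t)=|t|\,u(y/|t|)+\la b,y\ra\log|t|+n(|t|\log|t|-|t|),\qquad t<0,
\end{equation}
of \eqref{eqn:flow}, with all $\lambda_i=0$. The metric $g(t)$ is $|t|$ times the pull-back of $g$ by an element of the complex torus.

Let $L:=\Delta-g(\nabla f,\nabla\,\cdot\,)$. Differentiating \eqref{eqn:soliton} shows that, on functions of $y$,
\begin{equation}\label{eqn:L}
Lh=u^{jk}h_{jk}-\la y,Dh\ra,\qquad L(Du)=-b .
\end{equation}
Moreover $\Box\big(h(y/|t|)\big)=-Lh$ at $t=-1$.

Our only input on existence is the following result. It is the theorem of \cite{SZ} when the $\nu_i$ are primitive, and it is contained in \cite{Do2,Le} in general.

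\begin{theo}\label{thm:compact}
If $P$ is bounded and simple and the $\nu_i$ lie in a lattice, then $P$ has a soliton potential whose metric extends to an orbifold K\"ahler metric on the associated compact toric orbifold.
\end{theo}

\begin{prop}\label{prop:soliton}
For the soliton of Theorem \ref{thm:compact}, the flow \eqref{eqn:selfsimilar} satisfies
\begin{equation}\label{eqn:E}
\rho_i\le1,\qquad\sqrt{D^2U(\xi,\xi)}\le\sum_ie^{-\psi(\rho_i)/2}\,\frac{|\la\nu_i,\xi\ra|}{\sqrt{l_i}} .
\end{equation}
In particular $u$ satisfies \eqref{eqn:main}.
\end{prop}

\begin{proof}
By scaling we may take $t=-1$. Fix $i$ and omit it. Lemma \ref{lem:rho} gives $L\log\rho\ge(\rho-1)/l$, and $\rho=1$ on $E$. Hence $\rho\le1$ by the maximum principle.

In fact $\rho<1$ on $X\setminus E$. Indeed $(L-1/l)\log\rho\ge0$, so by the strong maximum principle the set $\{\rho=1\}$ is open and closed in the connected set $X\setminus E$. It is not all of $X\setminus E$, because $\rho=0$ where $l$ is maximal.

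By \eqref{eqn:logl}, the function $L\log l=-1+(1-\rho)/l$ extends smoothly to $X$. The operator $L$ is self-adjoint for the measure $e^{-f}dV_g$, and its kernel consists of the constants. So there are a constant $c$ and a smooth invariant function $F$ with $LF=L\log l+c$. Put
$$G:=F-\log l .$$
Then $LG=c$ on $X\setminus E$, so that $G(y/|t|)-c\log|t|$ solves the heat equation.

The function $\Phi$ of Lemma \ref{lem:key} depends only on $y/|t|$, and thus $\Box\Phi=-L\Phi$. Since
$$l|\nabla G|^2=\rho-2g(\nabla F,\nabla l)+l|\nabla F|^2,$$
the function $e^\Phi$ is continuous on $X$ and equals $1$ on $E$. At a maximum point of $\Phi$ in $X\setminus E$ we would have $L\Phi\le0$, contrary to Lemma \ref{lem:key}(1). Therefore $\Phi\le0$. Restoring the index,
\begin{equation}\label{eqn:green}
l_i|\nabla G_i|^2\le e^{-\psi(\rho_i)} .
\end{equation}

Each component of $x+\sum_i\nu_iG_i$ is smooth on $X$. By \eqref{eqn:L} its image under $L$ is constant, so it is itself constant. Hence
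$$\nabla\la\xi,x\ra=-\sum_i\la\nu_i,\xi\ra\nabla G_i ,$$
and \eqref{eqn:E} follows from \eqref{eqn:dual} and \eqref{eqn:green}. This gives the upper bound in \eqref{eqn:main}. The lower bound follows from \eqref{eqn:dual}, $\rho_i\le1$ and the Cauchy-Schwarz inequality.
\end{proof}

For a general flow, the same estimates hold up to errors caused by the initial metric.

\begin{prop}\label{prop:flow}
For the flow in Theorem \ref{thm:flow} there is a constant $A$, independent of $t$, such that
$$\rho_i\le1+Al_i,\qquad\sqrt{D^2U(\xi,\xi)}\le\sum_ie^{-\psi(\rho_i)/2}\,\frac{|\la\nu_i,\xi\ra|}{\sqrt{l_i}}+A|\xi| .$$
\end{prop}

\begin{proof}
Fix $i$ and omit it. Choose $A_0>0$ with $\rho\le e^{A_0l}$ at $t=0$. The function $\log\rho-A_0l$ vanishes on $E$. Wherever it is positive, Lemma \ref{lem:rho} gives
$$\Box(\log\rho-A_0l)\le(1-\rho)/l+A_0<0 .$$
So $\rho\le e^{A_0l}$ for all $t$. The first estimate follows, since $l$ is uniformly bounded.

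Choose a function $\chi$ with $\chi'(s)=-e^{-A_0s}/s$. Then $\chi(s)+\log s$ is smooth at $s=0$. Let $F$ solve $\Box F=(\rho-1)/l$ on $X\times[0,t_*)$ with initial value $\chi(l)+\log l$, and put $G=F-\log l$. Then $\Box G=0$ off $E$. As before, $e^\Phi$ is continuous and $\Phi=0$ on $E$. At $t=0$ we have
$$\Phi=\log\rho-2A_0l+\psi(\rho)\le0 .$$

Suppose that $\Phi-\varepsilon t$ has a positive maximum on $X\times[0,t_1]$ for some $\varepsilon>0$ and $t_1<t_*$. It occurs off $E$ and at a positive time. If $\rho<1$ there, then $\Box\Phi\ge\varepsilon$, contrary to Lemma \ref{lem:key}(1). If $\rho\ge1$ there, then $\tilde\Phi-\varepsilon t$ has a maximum at the same point, since $\tilde\Phi\le\Phi$ with equality at that point. This contradicts Lemma \ref{lem:key}(2). So \eqref{eqn:green} holds for all $t$.

Finally, $H:=\la\xi,x\ra+\sum_i\la\nu_i,\xi\ra G_i$ is smooth on $X\times[0,t_*)$ and $\Box H=0$. Thus $\Box|\nabla H|^2\le0$, which gives $|\nabla H|\le A|\xi|$. The second estimate follows from \eqref{eqn:dual}.
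\end{proof}

\section{Existence of K\"ahler-Ricci solitons}\label{section:existence}

Now let $P$ be arbitrary. If $P$ is unbounded, add the normal $\nu_0=-\varepsilon\sum_i\nu_i$. For small $\varepsilon>0$ this gives a bounded polytope with no redundant inequality. These two properties survive small perturbations of the normals, and a generic rational perturbation is simple. We obtain polytopes $P_k$ to which Theorem \ref{thm:compact} applies, with normals
$$\nu_i^k\to\nu_i\quad(1\le i\le d),\qquad\nu_0^k\to0 .$$
The index $0$ is absent if $P$ is bounded. Let $u_k$ be the soliton potential of $P_k$, with vector $b_k$. Adding a linear function does not affect \eqref{eqn:soliton}, so we may assume $Du_k(0)=0$.

\begin{prop}\label{prop:existence}
A subsequence of $u_k$ converges in $C^\infty_{\rm loc}(P)$ to a soliton potential $u$ satisfying \eqref{eqn:main}.
\end{prop}

\begin{proof}
By Proposition \ref{prop:soliton}, the eigenvalues of $D^2u_k$ are uniformly bounded above and away from zero on compact subsets of $P$. Equation \eqref{eqn:soliton} at $y=0$ then bounds $u_k(0)$. So $u_k$ is locally bounded in $C^2$, and \eqref{eqn:soliton} near $0$ bounds $b_k$. The Evans-Krylov and Schauder estimates give a smooth subsequential limit $u$. It satisfies \eqref{eqn:soliton}, and it satisfies \eqref{eqn:main} because $\nu_0^k\to0$.

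Integrating the lower bound in \eqref{eqn:main} along the segment from $0$ to $y$ gives
$$\la y,Du(y)\ra\ge\max_i\,(l_i(y)-1)\log l_i(y).$$
As $y$ leaves the compact subsets of $P$, either $y$ stays bounded and $\min_il_i\to0$, or $|y|\to\infty$ and $\max_il_i\ge c|y|$, along a subsequence. In both cases $|Du|\to\infty$. So $Du$ is a proper local diffeomorphism, and $Du(P)=\RR^n$.
\end{proof}

\begin{prop}\label{prop:unique}
The soliton potential is unique up to adding a linear function. Its metric is Einstein if and only if $P$ is bounded with barycenter $0$.
\end{prop}

\begin{proof}
The Legendre transform $\phi$ of a soliton potential is smooth on $\RR^n$. It grows at least linearly because $0\in P$. By \eqref{eqn:soliton}, $D\phi$ pushes $e^{-\phi}dx$ forward to the measure $e^{-\la b,y\ra}dy$ on $P$. This measure is therefore finite, so $b$ is positive on the nonzero vectors of the recession cone of $P$. Moreover
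$$\int_Py\,e^{-\la b,y\ra}dy=\int_{\RR^n}D\phi\,e^{-\phi}dx=0 .$$
Thus $b$ is the unique critical point of the strictly convex function $b\mapsto\int_Pe^{-\la b,y\ra}dy$. By \cite[Theorem 2]{CK}, a finite convex function $\phi$ on $\RR^n$ with $\int e^{-\phi}<\infty$ is determined up to translation by the push-forward of $e^{-\phi}dx$ under $D\phi$. This proves uniqueness.

If $g$ is Einstein, then $\nabla^2f$ is a constant multiple $cg$ of $g$. Then $Lf=-f$ reads $|\nabla f|^2=f+2nc$. If $b\neq0$, differentiating gives $c=\frac12$, so $g$ is Ricci-flat. Thus $g$ has Einstein constant $\frac12$, which is what the statement refers to (see Remark \ref{rem:einstein}), exactly when $b=0$. This happens exactly when $P$ is bounded with barycenter $0$.
\end{proof}

\begin{rem}\label{rem:einstein}
In Theorem \ref{thm:main} and Proposition \ref{prop:unique}, ``Einstein'' means $\Ric=\frac12g$, as in the compact case. Ricci-flat cones such as $\CC^n$ are regarded as solitons with $b\ne0$.
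\end{rem}

Let $\dist_u$ be the distance of the metric $D^2u$ on $P$. Each $l_i$ is monotone along segments, so \eqref{eqn:main} gives
\begin{equation}\label{eqn:dist}
2\max_i\delta_i\le\dist_u(y,y')\le2e^{1/10}\sum_i\delta_i,\qquad\delta_i:=\big|\sqrt{l_i(y)}-\sqrt{l_i(y')}\big| .
\end{equation}

\begin{prop}\label{prop:completion}
If $P$ is rational, the completion $\hat X$ of $(P\times T,g)$ is homeomorphic to $X$.
\end{prop}

\begin{proof}
By \eqref{eqn:dist}, the completion of $(P,\dist_u)$ is $\bar P$, and its closed bounded sets are compact. The vector $\nu_i\in\mathrm{Lie}(T)$ has $g$-length $2|\nabla l_i|\le2\sqrt{l_i}$, and these vectors span $\mathrm{Lie}(T)$. Hence the identity extends to a continuous proper surjection $\pi:\bar P\times T\to\hat X$, which separates points with different $y$.

Fix $y_*\in\bar P$, and let $T_*$ be the subtorus generated by the $\nu_i$ with $l_i(y_*)=0$. The diameter of the $T_*$-orbits tends to zero as $y\to y_*$. On the other hand, a character $e^{\sqrt{-1}\la m,\theta\ra}$ that is trivial on $T_*$ has gradient of norm $\frac12\sqrt{D^2u(m,m)}$. By \eqref{eqn:main} this is bounded near $y_*$. So $\pi(y_*,\theta)=\pi(y_*,\theta')$ if and only if $\theta-\theta'\in T_*$. The resulting quotient of $\bar P\times T$ is the usual topological model of $X$; see \cite{BGL}.
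\end{proof}

\section{Curvature of K\"ahler-Ricci solitons}\label{section:curvature}

We use the interior estimates of Sherman and Weinkove \cite{SW} in the following form. Suppose a K\"ahler-Ricci flow on $B_1\times[-1,0]$, with $B_1\subset\CC^n$ the unit ball, lies between $N^{-1}$ and $N$ times the Euclidean metric. Then its derivatives of each order are bounded on $B_{1/2}\times\{0\}$ in terms of $n$, $N$ and the order. Our task is to pass from action-angle coordinates to complex coordinates.

Consider a flow as in section \ref{section:metrics}, and suppose that $\nu_1,\dots,\nu_n$ are independent. Take them as the standard basis, and use $w_i:=\sqrt{l_i}$, $i\le n$, as coordinates in place of $y$. Given a point $(w^0,t_0)$ and $r>0$, set $a_i:=(w_i^0)^2+r^2$ and
$$\cB:=\{(w,t)\mid w_i\ge0,\ |w_i-w_i^0|<r\ (i\le n),\ t_0-r^2\le t\le t_0\}.$$
On $\cB$ we have $l_i\le2a_i$ for $i\le n$.

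\begin{lem}\label{lem:local}
Suppose that on $\cB$ we have $l_j>0$ for $j>n$, and, for $i\le n$,
\begin{equation}\label{eqn:hyp}
\rho_i\le1+\Lambda\sqrt{l_i/a_i},\qquad\sqrt{l_i}\,|\nabla x_i|\le e^{-\psi(\rho_i)/2}+\Lambda\sqrt{l_i/a_i}.
\end{equation}
Then there are coordinates \eqref{eqn:chart}, and constants $c,C>0$ depending only on $n$ and $\Lambda$, with the following property. If $z^0$ lies over $w^0$ at time $t_0$, then on $B(z^0,cr)\times[t_0-c^2r^2,t_0]$,
$$C^{-1}l_i\le|z_i|^2\le Cl_i,\qquad C^{-1}|dz|^2\le g(t)\le C|dz|^2 .$$
In particular $|\Rm|(z^0,t_0)\le Cr^{-2}$.
\end{lem}

\begin{proof}
We write $\simeq$ for equality up to a factor bounded in terms of $n$ and $\Lambda$. By \eqref{eqn:hyp}, $U^{ii}\le Cl_i$ and $U_{ii}\le C/l_i$. Hence
\begin{equation}\label{eqn:diag}
D^2U\simeq\mathrm{diag}(1/l_1,\dots,1/l_n)\quad\text{on }\cB .
\end{equation}

\emph{Step 1: oscillation in space.} Put $\delta=\sqrt{l_i/a_i}$ and $m=l_i|\nabla x_i|^2$, so that $m\le e^{-\psi(\rho_i)}+C\delta$. By \eqref{eqn:dual}, $m\rho_i\ge1$ and
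$$l_i|\nabla(x_i-\log l_i)|^2=m-2+\rho_i .$$
We claim that this is at most $C\delta$. If $\rho_i\ge1$, the claim follows at once from \eqref{eqn:hyp}. Otherwise put $s=1-\rho_i\in(0,1]$, and note that $-\psi(\rho_i)\le s$. Then
$$1\le m\rho_i\le(1-s)e^s+C\delta\le1-s^2/2+C\delta .$$
So $s^2\le C\delta$, and $m-2+\rho_i\le e^s-1-s+C\delta\le s^2+C\delta\le C\delta$, as claimed.

Together with \eqref{eqn:diag}, the claim gives
$$|\partial_{w_j}(x_i-\log l_i)|\le Cw_i^{-1/2}a_i^{-1/4}\qquad(j\le n).$$
Starting from any point of $\cB$, first move $w_i$ to $w_i^0+r/2\simeq\sqrt{a_i}$, and then move the other coordinates to $w_j^0$. Each move changes $x_i-\log l_i$ by at most $C$. So this function has oscillation at most $C$ on each time slice of $\cB$.

\emph{Step 2: oscillation in time.} Let $t=t_0-h$ with $0<h\le r^2/9$. Put $p_j=(w_j^0)^2+h$, and let $y_1$ be the point with $l_j(y_1,t_0)=p_j$ for $j\le n$. Let $S$ be the segment through $y_1$ in the $i$-th coordinate direction, of half-length $\ell=\frac12\sqrt{hp_i}$. On $S\times[t,t_0]$ we have
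$$p_j/2\le l_j\le3p_j,\qquad|w_j-w_j^0|\le\tfrac52\sqrt h<r\qquad(j\le n).$$
By \eqref{eqn:flow} and \eqref{eqn:diag}, $\partial_tU=-\sum_j\log p_j+O(1)$ on this set. Hence $U(\cdot,t)-U(\cdot,t_0)$ has oscillation at most $Ch$ on $S$, and its second derivative along $S$ is at most $C/p_i$ in absolute value. Interpolation gives
\begin{equation}\label{eqn:time}
|x_i(y_1,t)-x_i(y_1,t_0)|\le Ch/\ell+C\ell/p_i\le C\sqrt{h/p_i}\le C .
\end{equation}

\emph{Step 3: the chart.} By Steps 1 and 2 we can choose the $\gamma_i$ so that $|z_i|^2\simeq l_i$ on the part of $\cB$ where $t\ge t_0-r^2/9$. Put $\zeta_i=w_ie^{\sqrt{-1}\theta_i}$. By \eqref{eqn:diag},
$$|d\zeta|^2\simeq g(t)\simeq\sum_il_i(dx_i^2+4d\theta_i^2)\simeq|dz|^2 .$$
Let $\zeta^0$ correspond to $z^0$. The map $F_t:\zeta\mapsto z$ is a local diffeomorphism on $B(\zeta^0,r)$, and $dF_t$ and its inverse are bounded by $C$. So its image contains $B(F_t(\zeta^0),r/C)$.

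By \eqref{eqn:time}, the $z$-coordinates of $(y_1,t)$ and $(y_1,t_0)$, with the angles of $\zeta^0$, differ by at most $C\sqrt h$. The $\zeta$-coordinates of both points are within $C\sqrt h$ of $\zeta^0$. Therefore $|F_t(\zeta^0)-z^0|\le C\sqrt h$. For small $c$, the image of $F_t$ thus contains $B(z^0,cr)$ whenever $h\le c^2r^2$. The curvature bound follows from \cite{SW} after rescaling.
\end{proof}

Next we choose the basis and the size of $\cB$. We define $\sigma(y,t)$ as before, using the functions $l_i(y,t)$.

\begin{lem}\label{lem:box}
There are $\varepsilon_0,\Lambda>0$, depending only on the normals, with the following property. Let $y_0\in\bar P_{t_0}$ and $0<\sigma:=\sigma(y_0,t_0)<\infty$. After renumbering, $\nu_1,\dots,\nu_n$ form a basis. Write $\nu_j=\sum_{i\le n}c_{ji}\nu_i$ for $j>n$. If $r^2\le\varepsilon_0\sigma$, then on the box $\cB$ at $(y_0,t_0)$,
\begin{equation}\label{eqn:box}
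l_j\ge\sigma/2\quad(j>n),\qquad\sum_{j>n}\frac{|c_{ji}|}{\sqrt{l_j}}\le\frac{\Lambda}{\sqrt{a_i}}\quad(i\le n).
\end{equation}
\end{lem}

\begin{proof}
Write $l_i^0=l_i(y_0,t_0)$. Go through the normals in order of increasing $l_i^0$, and keep each one that is independent of those already kept. For the resulting basis, $c_{ji}\ne0$ implies $l_i^0\le l_j^0$. The normal $\nu_j$ and the $\nu_i$ with $c_{ji}\ne0$ are dependent, so $l_j^0\ge\sigma$.

If $c_{ji}\neq0$ and $\varepsilon_0\le1$, it follows that $a_i\le2l_j^0$, and that $|l_i-l_i^0|\le3\sqrt{\varepsilon_0}\,l_j^0$ on $\cB$. Now
$$l_j-l_j^0=\Big(1-\sum_ic_{ji}\Big)(t_0-t)+\sum_ic_{ji}(l_i-l_i^0),$$
and the $c_{ji}$ take only finitely many values. So $l_j\ge l_j^0/2$ on $\cB$ if $\varepsilon_0$ is small. Both inequalities follow.
\end{proof}

If $d=n$, then $u^0$ plus a constant is a soliton potential, and its metric is flat and smooth in the coordinates \eqref{eqn:chart}. In the next two propositions we assume $d>n$.

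\begin{prop}\label{prop:upper}
Let $y_0\in\bar P$ with $\sigma(y_0)>0$. Near the points over $y_0$, the soliton $g$ extends to a smooth K\"ahler metric in coordinates \eqref{eqn:chart}, with $|z_i|^2$ comparable to $l_i$. Moreover $|\Rm|(y_0)\le C(P)/\sigma(y_0)$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:box} to the functions $l_i=-t+\la\nu_i,y\ra$ at $(y_0,-1)$, with $r^2=\varepsilon_0\sigma(y_0)$. For the self-similar flow of $u_k$, use the same numbering and the same box in the coordinates $(w,t)$.

The coefficients $c_{ji}$ and the functions $l_j$ of $P_k$ converge to those of $P$, uniformly on the bounded set $\cB$. For the added facet, $c_{0i}\to0$ and $l_0\to|t|\ge1$. So for large $k$ all the remaining $l_j$ of $P_k$ are positive on $\cB$, and the second inequality of \eqref{eqn:box} holds for $P_k$ with $2\Lambda$, the index $0$ included. Take for $\xi$ in \eqref{eqn:E} the $i$-th vector of the basis dual to $\nu_1^k,\dots,\nu_n^k$. This gives \eqref{eqn:hyp} with the constant $2e^{1/10}\Lambda$.

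By Lemma \ref{lem:local} and \cite{SW}, the metrics $g_k$ are bounded in $C^\infty$ on balls of radius $cr/2$, and $|\Rm(g_k)|\le Cr^{-2}$ at the centers. The constants $\gamma_i$ stay bounded because $u_k$ converges in $P$. The maps $\zeta\mapsto z$ are uniformly bi-Lipschitz near $\zeta^0$. A subsequential limit is a smooth K\"ahler metric that agrees with $g$ where $z_1\cdots z_n\ne0$, and it has the stated properties.
\end{proof}

\begin{prop}\label{prop:lower}
The second inequality in \eqref{eqn:curv} holds.
\end{prop}

\begin{proof}
Fix $y_0\in P$ and put $\sigma=\sigma(y_0)$. Choose a minimal dependent family $(\nu_i)_{i\in I}$ with $l_i(y_0)\le\sigma$ for $i\in I$. All constants below depend only on $P$.

We use Hoffman's lemma \cite{Ho}: the distance from a point to the solution set of a solvable system of linear inequalities is at most a constant times the largest violation, and the constant depends only on the coefficient matrix. For $i\in I$ it gives a point $q_i$ in the relative interior of the $i$-th facet with $|q_i-y_0|\le C\sigma$.

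The system $l_k\ge\varepsilon\sigma$, $k=1,\dots,d$, is solvable for a fixed small $\varepsilon>0$. This is clear if some vector pairs positively with all the $\nu_k$. Otherwise a nontrivial nonnegative combination of the $\nu_k$ vanishes. Then the function $\sigma$ is bounded on $P$, and $y=0$ is a solution. So the system has a solution $y_1$ with $|y_1-y_0|\le C\sigma$.

Let $M$ be the supremum of $|\Rm|$ on the segments $(q_i,y_1]$, $i\in I$. Put $\Theta_{ij}=g(\nabla l_i,\nabla l_j)$. Differentiating $u^{ab}=\phi_{ab}$ twice gives
$$\partial_{y_c}\partial_{y_e}u^{ab}=\phi^{cj}\phi^{ek}(\phi_{abjk}-\phi^{pq}\phi_{abp}\phi_{jkq}),$$
and the bracket is a constant multiple of the curvature tensor (see \cite{Do1}). Since $|\nabla l_i|^2\le l_i$, we get
$$|\partial_\xi\partial_\eta\Theta_{ij}|\le C|\Rm|\sqrt{D^2u(\xi,\xi)\,D^2u(\eta,\eta)\,l_il_j}.$$
At the point $q_i+s(y_1-q_i)$, $0<s\le1$, we have $l_k\ge\varepsilon s\sigma$ for all $k$, $l_i\le Cs\sigma$, and $l_j\le C\sigma$ for $j\in I$. By \eqref{eqn:main}, $|\frac{d}{ds}D\Theta_{ij}|\le CM\sigma s^{-1/2}$ there. Hence
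\begin{equation}\label{eqn:parallel}
|D\Theta_{ij}(y_1)-D\Theta_{ij}(q_i)|\le CM\sigma\qquad(i,j\in I).
\end{equation}
Here $\Theta_{ij}$ is smooth up to $q_i$ by Proposition \ref{prop:upper}. It vanishes on the $i$-th facet, and $\Theta_{ii}=l_i+O(l_i^2)$. Thus $D\Theta_{ij}(q_i)\in\RR\nu_i$ and $D\Theta_{ii}(q_i)=\nu_i$.

If $I=\{i,j\}$, then $\nu_j=-c\nu_i$ with $c>0$, and $\Theta_{jj}=c^2\Theta_{ii}$. So \eqref{eqn:parallel} gives $(c+c^2)|\nu_i|\le CM\sigma$.

If $|I|\ge3$, any two of the normals in $I$ are independent. For $i\ne j$, the vector $D\Theta_{ij}(y_1)$ is within $CM\sigma$ of both lines $\RR\nu_i$ and $\RR\nu_j$. So its length is at most $CM\sigma$. A relation $\sum_{j\in I}c_j\nu_j=0$ with all $c_j\ne0$ gives $\sum_jc_j\Theta_{ij}=0$, and hence $|c_i\nu_i|\le CM\sigma$.

In both cases $M\ge1/(C\sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) is Propositions \ref{prop:existence} and \ref{prop:unique}, and \eqref{eqn:curv} is Propositions \ref{prop:upper} and \ref{prop:lower}. For each dependent family $I$, the infimum of $\max_{i\in I}l_i$ over $\bar P$ is the value of a linear program, so it is attained. Therefore $\inf_P\sigma>0$ if and only if $P$ is simple. This proves (2).

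The first claim of (3) is Proposition \ref{prop:completion}. In the orbifold case, Proposition \ref{prop:upper} shows that $\hat X$ is a complete K\"ahler orbifold. It also shows that the identification $P\times T\cong(\CC^*)^n$ extends to an open embedding $\hat X\to X$, whose image meets every orbit of the complex torus. By \eqref{eqn:dist}, $|\nabla l_i|\le\sqrt{l_i}$ grows at most linearly in the distance, so the fields $\nabla l_i$ are complete on $\hat X$. The image is thus invariant under the complex torus, and equals $X$.

For the last claim, it suffices to show that in each dimension there are finitely many $P$, up to $GL(n,\ZZ)$, with $X$ smooth and all $\beta_i=1$. Let $Q=\mathrm{conv}(0,\nu_1,\dots,\nu_d)$. Any $\nu\in Q$ attains its minimum over $\bar P$ at a vertex, and this minimum is at least $-1$. So $\nu=\sum c_i\nu_i$, summed over the normals at that vertex, with $c_i\ge0$ and $\sum c_i\le1$. Hence $Q$ is a union of at most $\binom dn$ unimodular simplices, and its only lattice points are $0$ and the $\nu_i$.

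If $\nu_i\equiv\nu_j\pmod2$ with $i\ne j$, their midpoint is a lattice point of $Q$. It must be $0$, since no inequality is redundant. Thus $d\le2^{n+1}$, and the volume of $Q$ is bounded in terms of $n$. This bounds the coordinates of all the $\nu_j$ in the basis of normals at one vertex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Let $t_0\ge t_*/2$ and $y_0\in P_{t_0}$. The functions $l_i$ and $\sigma$ are uniformly bounded. So we can take $r^2=\varepsilon\sigma(y_0,t_0)$, with a fixed $\varepsilon\le\varepsilon_0$ so small that $r^2\le t_*/2$. The numbers $a_i$ are bounded too. Hence Proposition \ref{prop:flow} and Lemma \ref{lem:box} give \eqref{eqn:hyp} with a uniform constant. By Lemma \ref{lem:local},
$$|\Rm|(y_0,t_0)\le C/\sigma(y_0,t_0).$$
For a dependent family $I$, put $m_I(t)=\min_{y\in\bar P_t}\max_{i\in I}l_i(y,t)$. This is the value of a linear program whose constraints depend affinely on $t$. So it extends to a continuous piecewise linear function on $[0,t_*]$. It is positive for $t<t_*$, because $P_t$ is simple. Therefore $m_I(t)\ge c(t_*-t)$, and $\sigma(y,t)\ge c(t_*-t)$.
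\end{proof}

\begin{ex}
Let $P=\{\sum_j|y_j|<1\}\subset\RR^n$ with $n\ge3$. Its normals are $(\pm1,\dots,\pm1)$ and its barycenter is $0$, so $g$ is K\"ahler-Einstein. A face of codimension $k$ lies on $2^{k-1}$ facets. Thus the Fano variety $X$ fails to be an orbifold exactly over the faces of codimension at least $3$. This locus $Z$ has positive dimension when $n\ge4$. By \eqref{eqn:dist} and Hoffman's lemma, $\sigma$ is comparable to $\dist_g(\cdot,Z)^2$. So $|\Rm|\le C\,\dist_g(\cdot,Z)^{-2}$, and this rate is attained near every point of $Z$.
\end{ex}

\begin{ex}
Let $X$ be the total space of $\mathcal O(-1,-1)\oplus\mathcal O(0,-1)$ over $\CC P^1\times\CC P^2$. Here $n=5$, $d=7$, and
$$l_1+l_2=1+l_6,\qquad l_3+l_4+l_5=1+l_6+l_7 .$$
The minimal dependent families are $\{1,2,6\}$, $\{3,4,5,6,7\}$ and $\{1,2,3,4,5,7\}$. Hence $\sigma$ is comparable to $1+l_6$, and the complete soliton on $X$ satisfies $|\Rm|\le C/(1+l_6)$. By \eqref{eqn:curv}, its curvature does not tend to zero at infinity near the noncompact divisor $E_6$. So this soliton has bounded curvature without being asymptotically conical.
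\end{ex}

\end{document}
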